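\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dip}{\upsilon}
\newcommand{\dips}{\upsilon_{\mathrm{s}}}
\newcommand{\qd}{{[1]}}
\newcommand{\vg}{v_{\mathrm{g}}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bZ}{\mathbf{Z}}
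\newcommand{\eps}{\varepsilon}

\renewcommand{\labelenumi}{(\roman{enumi})}
\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for a shallow water system]{Soliton resolution and the distribution of energy for the two-component Camassa--Holm shallow water system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We determine the long-time behavior of all finite energy conservative solutions of the two-component Camassa--Holm system on a background of positive density.
 By means of the generalized isospectral problem of J.\ Eckhardt and A.\ Kostenko, every such solution is split into solitary waves and a remainder whose energy spreads over the velocities $x/t$ according to an explicit absolutely continuous law.
 Large data, infinitely many solitary waves, vacuum and wave-breaking are all admitted.
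\end{abstract}

\maketitle

\section{Introduction}

 Among the integrable models for waves that travel in both directions on shallow water, considerable attention has been paid to the two-component Camassa--Holm system
 \begin{align}\label{eqn2CH}
 \begin{split}
  u_t-u_{xxt}+2\kappa u_x+3uu_x+\rho\rho_x & = 2u_xu_{xx}+uu_{xxx}, \\
  \rho_t+(u\rho)_x & = 0,
 \end{split}
 \end{align}
 where $\kappa$ is a real constant.
 It was found by Olver and Rosenau \cite{olro96} and later derived in hydrodynamics by Constantin and Ivanov \cite{coiv08}.
 In this interpretation, $u$ is a horizontal velocity and $\rho\geq0$ describes the free surface, the state of rest being $u=0$, $\rho=1$.
 The natural class of solutions is thus singled out by finiteness of the energy
 \begin{align}\label{eqnEnergy}
  \int_\R u^2+u_x^2+(\rho-1)^2\,dx.
 \end{align}
 Smooth solutions are global as long as $\rho$ is initially bounded away from zero \cite{guyi10, grhora12}.
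 In the presence of vacuum, waves may break and energy may concentrate on sets of measure zero.
 One can then continue them as {\em global conservative solutions} \cite{brco07, grhora12}, which keep track of the concentrated energy in an additional measure.

 Linear waves around the state of rest have their phase velocities in the interval $\Sigma=[c_-,c_+]$ between the two zeros of the polynomial
 \begin{align}
  R(\zeta)=\zeta^2-2\kappa\zeta-1.
 \end{align}
 A linear wave with phase velocity $s$ transports energy with the group velocity
 \begin{align}\label{eqnvg}
  \vg(s)=\frac{s^2(s-\kappa)}{1+\kappa s}, \quad s\in\Sigma.
 \end{align}
 Every speed $c$ outside of $\Sigma$ belongs to a smooth solitary wave $(Q_c,\rho_c)$, whose energy we call $E(c)$.
 The {\em soliton resolution conjecture} predicts that any solution eventually consists of such waves and a part that disperses.

 For the system~\eqref{eqn2CH}, the inverse scattering transform with rapidly decaying data and the multi-soliton solutions are discussed in \cite{hoiv11}; see also \cite{chlizh06}.
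 Orbital stability is known for a single solitary wave \cite{chliqi11} and for well separated trains \cite{li15}.
 However, we know of no result on resolution, or even on asymptotic stability of one solitary wave, in the energy space.
 The literature is richer for the scalar Camassa--Holm equation ($\rho\equiv0$), where we only mention \cite{bokoshte09, ecte13} for long-time asymptotics and \cite{mo18, chlaliwa26} for asymptotic stability.
 These articles require the momentum $u-u_{xx}$ to be at least a finite measure, and mostly impose a sign condition on it as well.
 The obstacle at finite energy is that Jost solutions need not exist, the number of eigenvalues may be infinite and singular spectrum may be embedded in the continuous one, so that the usual Riemann--Hilbert problem is not available.

 Our point of departure is an idea of Eckhardt and Kostenko \cite{ecko14}.
 They observed that colliding peakons remain isospectral if the energy that disappears from $u$ is entered into the spectral problem as a measure $\dip$ in front of $z^2$.
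 In our setting, their problem reads
 \begin{align}\label{eqnISP}
  -f''+\frac14 f=z\,(\omega+\kappa)f+z^2\dip f, \qquad \omega=u-u_{xx},
 \end{align}
 where $\dip$ consists of $\rho^2dx$ and the concentrated energy.
 We apply the same mechanism to limits as $t\to\infty$ in place of limits at a collision.
 Since any loss of compactness is absorbed by $\dip$, the problems~\eqref{eqnISP} with bounded energy form a compact family, and long-time limits can be identified through their spectral data.

 In this way, we will establish that {\em every conservative solution with finite energy resolves into solitary waves and radiation}.
 The speeds of the waves are the numbers $c\notin\Sigma$ for which $1/(2c)$ is an eigenvalue of~\eqref{eqnISP}.
 Moreover, we are able to locate all of the remaining energy.
 If $\En_{\mathrm{rad}}$ is the energy measure of the solution after the solitary waves have been subtracted, then
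 \begin{align}\label{eqnIntro}
  \lim_{t\to\infty}\int_\R\varphi\Bigl(\frac xt\Bigr)d\En_{\mathrm{rad}}(x,t)
  =\frac2\pi\int_\Sigma\varphi(\vg(s))\log\frac1{T(s)}\sqrt{|R(s)|}\,ds
 \end{align}
 for all bounded continuous functions $\varphi$, where $T$ is the transmission probability of the initial data.
 In particular, the remainder tends to zero in the energy norm on all intervals of length $o(t)$.
 The precise statements are Theorem~\ref{thmMain} and Corollary~\ref{corRad}.

 Several further ideas are borrowed from elsewhere.
 That the local intensity of radiation is governed by $\log T$ at the stationary points goes back to Zakharov and Manakov \cite{zama76} for the nonlinear Schr\"odinger equation with decaying data.
 Our trace formulas are proved by the method of Killip and Simon \cite{kisi03}.
 The fact that long-time limits are reflectionless is modeled on the results of Breimesser, Pearson \cite{brpe00} and Remling \cite{re11} about spatial limits, while the use of Hardy spaces under a Szeg\H{o} condition is in the spirit of \cite{voyu02}.
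 The conservation law for the reciprocal of the diagonal Green's function is the analogue of the one employed by Killip and Vi\c{s}an \cite{kivi19}.

 The article is arranged as follows.
 Section~\ref{secSol} fixes the class of solutions.
 In Section~\ref{secSP}, we study the spectral problem~\eqref{eqnISP} and characterize solitary waves in its terms.
 Section~\ref{secTF} expresses the energy on a half-line through the corresponding Weyl--Titchmarsh function.
 The time evolution of the spectral quantities is the subject of Section~\ref{secFlow}, after which the main results are derived in Section~\ref{secLT}.
 Some facts about analytic functions are deferred to Appendix~\ref{App}.

\section{Global conservative solutions}\label{secSol}

 We begin with the phase space.

 \begin{definition}
  The set $\D$ consists of all pairs $(u,\mu)$, where $u\in H^1(\R)$ is real-valued and $\mu$ is a Borel measure of the form
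  \begin{align}
   \mu=u'^2dx+\dip, \qquad \dip=\rho^2dx+\dips,
  \end{align}
  with $\rho\geq0$, $\rho-1\in L^2(\R)$ and a finite non-negative singular measure $\dips$.
  The energy measure of such a pair is
  \begin{align}\label{eqnEn}
   \En=\bigl(u^2+u'^2+(\rho-1)^2\bigr)dx+\dips=\mu+(u^2+1-2\rho)dx.
  \end{align}
 \end{definition}

 A sequence $(u_n,\mu_n)$ is said to {\em converge weakly} to $(u,\mu)$ if the energies $\En_n(\R)$ are bounded, $u_n\to u$ locally uniformly and $\mu_n\to\mu$ vaguely.
 This does not entail convergence of the densities $\rho_n$ to $\rho$, not even in a weak sense.

 \begin{lemma}\label{lemComp}
  Every sequence in $\D$ with bounded energies has a subsequence such that $(u_n,\mu_n)$ converges weakly to some $(u,\mu)\in\D$ and $\rho_n-1$ converges weakly in $L^2(\R)$ to some $\bar\rho-1$.
  In this case, one has $\bar\rho\leq\rho$ and
  \begin{align}\label{eqnDefect}
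   \En_n\to\En+2(\rho-\bar\rho)dx \quad\text{vaguely}.
  \end{align}
 \end{lemma}

 \begin{proof}
  As $\mu_n\leq2\En_n+2dx$, the limits $u$, $\mu$ and $\bar\rho$ exist along a subsequence.
  Weak lower semicontinuity gives $\mu\geq(u'^2+\bar\rho^2)dx$.
  Hence $\dip=\mu-u'^2dx$ is non-negative and its density $\rho^2$ satisfies $\rho\geq\bar\rho$.
  Now~\eqref{eqnDefect} follows from~\eqref{eqnEn}.
  It shows that $\En(\R)$ is finite, so that $(u,\mu)\in\D$.
 \end{proof}

 \begin{definition}\label{defSol}
  A global conservative solution is a weakly continuous curve $t\mapsto(u(\,\cdot\,,t),\mu(\,\cdot\,,t))$, $t\geq0$, in $\D$ with bounded energy such that
  \begin{align}\label{eqnWeak}
   u_t+uu_x+P_x & =0, & \mu_t+(u\mu)_x & =2(u^2+2\kappa u-P)u_x
  \end{align}
  hold in the sense of distributions, where $P=\frac12\E^{-|\cdot|}\ast\bigl(u^2+2\kappa u+\frac12\mu\bigr)$.
 \end{definition}

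 Global classical solutions of~\eqref{eqn2CH} with $\rho\geq0$ and finite energy are of this kind, with $\mu=(u_x^2+\rho^2)dx$.
 For general initial data, such solutions are constructed in \cite{grhora12}; the measure used there is our $\mu-(2\rho-1)dx$, and the details are written out for $\kappa=0$.
 We will use nothing but Definition~\ref{defSol}.

 In order to describe the solitary waves, note that $c_\pm=\kappa\pm\sqrt{\kappa^2+1}$.
 Thus zero is an interior point of $\Sigma$ and the denominator in~\eqref{eqnvg} is positive on $\Sigma$.
 We write $\sqrt R$ for the branch on $\C\backslash\Sigma$ that behaves like $\zeta$ at infinity.
 Given $c\in\R\backslash\Sigma$, let $c_*$ be the nearest endpoint of $\Sigma$.
 The function
 \begin{align*}
  W_c(a)=\frac{a^2R(c-a)}{(c-a)^2}
 \end{align*}
 is positive between its double zero at the origin and its simple zero at $c-c_*$.
 Hence the solution $Q_c$ of $2Q''=W_c'(Q)$ with $Q(0)=c-c_*$ and $Q'(0)=0$ is even, and $|Q_c|$ decreases strictly and exponentially to zero on $[0,\infty)$.
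 It satisfies $Q_c'^2=W_c(Q_c)$ and, together with
 \begin{align}
  \rho_c=\frac{c}{c-Q_c},
 \end{align}
 forms the profile of the solitary wave of~\eqref{eqn2CH} with speed $c$; see \cite{coiv08, chliqi11}.
 We set $\mu_c=(Q_c'^2+\rho_c^2)dx$.
 In terms of $d=c-Q_c$, the energy density equals $2Q_c^2(d-\kappa)/d$.
 Taking $d$ as the variable of integration and integrating by parts, one finds the total energy
 \begin{align}\label{eqnEc}
  E(c)=4\int_{c_*}^c\frac{(c-s)(s-\kappa)}{\sqrt{R(s)}}\,ds=4\int_{c_*}^c\sqrt{R(s)}\,ds>0.
 \end{align}

\section{The generalized spectral problem}\label{secSP}

 Let $(u,\mu)\in\D$.
 It is convenient to use the velocity $\zeta$ as the spectral parameter, so we always put
 \begin{align}
  z=\frac1{2\zeta}, \qquad k=\frac{\sqrt{R(\zeta)}}{2\zeta}.
 \end{align}
 Then $k^2=\frac14-\kappa z-z^2$, the real part of $k$ is positive outside of $\Sigma$ and the boundary values of $k$ on $\Sigma\backslash\{0\}$ are purely imaginary.

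 A solution of~\eqref{eqnISP} is a function $f\in H^1_{\mathrm{loc}}(\R)$ that satisfies the equation in the sense of distributions.
 With the quasi-derivative $f^\qd=f'-zu'f$, this is the same as
 \begin{align}\label{eqnSys}
  \begin{pmatrix}f\\ f^\qd\end{pmatrix}'=\bU\begin{pmatrix}f\\ f^\qd\end{pmatrix}, \qquad
  \bU=\begin{pmatrix}zu' & 1\\ \frac14-z(u+\kappa)-z^2\mu & -zu'\end{pmatrix}.
 \end{align}
 In particular, $f^\qd$ is locally of bounded variation and will be taken left-continuous.
 Initial value problems for~\eqref{eqnSys} have unique solutions, which are real entire in $z$, and the Wronskian $fh^\qd-f^\qd h$ of two solutions is constant; see \cite[Appendix~A]{ec17}.
 Every solution also satisfies
 \begin{align}\label{eqnLag}
  d\im\bigl(\zeta\bar ff^\qd\bigr)=\im\zeta\,\Bigl(|f'|^2dx+\frac14|f|^2dx+|zf|^2d\dip\Bigr).
 \end{align}
 The matrix $\bU$ is an affine function of $(u,\mu)$, which is the reason for the next result.

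 \begin{lemma}\label{lemLoc}
  Let $J$ be a closed interval of length one.
  \begin{enumerate}
   \item Every solution obeys $\sup_J(|f|+|f^\qd|)+\|f'\|_{L^2(J)}\leq C\|f\|_{L^2(J)}$, where $C$ only depends on bounds for $|z|$ and the energy.
   \item If $(u_n,\mu_n)\to(u,\mu)$ weakly and $f_n$ are corresponding solutions that are bounded in $L^2(J)$, then a subsequence converges locally uniformly to a solution $f$ for $(u,\mu)$, and $f_n^\qd(x)\to f^\qd(x)$ whenever $\mu(\{x\})=0$.
  \end{enumerate}
 \end{lemma}

 \begin{proof}
  By Gronwall's inequality, all values of $|f|+|f^\qd|$ on $J$ are uniformly comparable.
  They control the norm of $f$ in $H^1(J)$ and the variation of $f^\qd$.
  If~(i) failed, there would be pairs and solutions $f_n$ with $|f_n|+|f_n^\qd|\asymp1$ on $J$ and $f_n\to0$ in $L^2(J)$, hence uniformly.
  Then $f_n^\qd$ would tend to zero in distributions and, by Helly's theorem, in $L^1(J)$, which is absurd.

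  In~(ii), the same bounds yield a subsequence such that $f_n$ converges locally uniformly and $f_n^\qd$ converges in $L^2_{\mathrm{loc}}(\R)$.
  This suffices to pass to the limit in every product in~\eqref{eqnSys}.
  Finally, if $\mu(\{x\})=0$, then the variation of $f_n^\qd$ on a small neighborhood of $x$ is small for all large $n$.
 \end{proof}

 Let us equip $H^1(\R)$ with the norm given by $\int|f'|^2+\frac14|f|^2dx$, so that the unit vector $\delta_x=\E^{-|\cdot-x|/2}$ represents evaluation at $x$.
 The distributions $\omega$ and $\dip-1$ belong to $H^{-1}(\R)$, with norms controlled by the energy.
 Therefore,
 \begin{align*}
  2\langle K(f_1,f_2),(h_1,h_2)\rangle=(\omega+\kappa)(f_1\bar h_1)+\int_\R f_2\bar h_1+f_1\bar h_2\,d\dip
 \end{align*}
 defines a self-adjoint operator $K$ in $H^1(\R)\oplus L^2(\R;\dip)$ whose norm is controlled by the energy too.
 Elimination of the second component turns $1-K/\zeta$ into the operator
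 \begin{align}\label{eqnL}
  L=-\partial^2+k^2-q, \qquad q=z\omega+z^2(\dip-1),
 \end{align}
 from $H^1(\R)$ to $H^{-1}(\R)$.
 In particular, we have $\|L^{-1}\|\leq|\zeta|/|\im\zeta|$.
 Multiplication by $q$ is compact between these spaces (approximate $q$ by test functions), so that $L$ is Fredholm for $\zeta\notin\Sigma$.
 The spectrum of $K$ outside of $\Sigma$ is thus a set $\sigma$ of isolated eigenvalues.
 It consists of those $c\in\R\backslash\Sigma$ for which~\eqref{eqnISP} with $z=1/(2c)$ has a nontrivial solution $f\in H^1(\R)$.
 These eigenvalues are simple since the Wronskian of two such solutions is integrable.

 Denote with $m_x$ the spectral measure of $K$ for the vector $(\delta_x,0)$.
 This is a probability measure on $\Sigma\cup\sigma$, and we set
 \begin{align}\label{eqnG}
  G(\zeta,x)=\int_\R\frac{dm_x(s)}{\zeta-s}, \qquad g(\zeta,x)=\zeta G(\zeta,x).
 \end{align}
 If $c\in\sigma$ and $f$ is a corresponding real solution, then the eigenvector is $(f,zf)$ and
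 \begin{align}\label{eqnwc}
  w_c(x):=m_x(\{c\})=\frac{f(x)^2}{\|f\|_{H^1}^2+z^2\int f^2d\dip}.
 \end{align}

 For non-real $\zeta$, the image of the Dirac measure at $x$ under $L^{-1}$ takes the value $g(\zeta,x)\neq0$ at $x$.
 Its restrictions to the two sides of $x$ extend to solutions $\psi_\pm(\zeta,\cdot\,)$ that lie in $H^1$ near $\pm\infty$.
 Such solutions are unique up to scalar multiples, so they have no zeros because $x$ was arbitrary.
 The Weyl--Titchmarsh functions
 \begin{align}
  M_\pm(\zeta,x)=\mp2\zeta\,\frac{\psi_\pm^\qd(\zeta,x)}{\psi_\pm(\zeta,x)}
 \end{align}
 are Herglotz--Nevanlinna functions of $\zeta$ by~\eqref{eqnLag}.
 Like the resolvent of $K$, they are meromorphic outside of $\Sigma$.
 The jump condition at $x$ shows that
 \begin{align}\label{eqnGM}
  g=\frac{\psi_+\psi_-}{\psi_+\psi_-^\qd-\psi_+^\qd\psi_-}, \qquad G=\frac{2}{M_++M_-}.
 \end{align}
 Near any point of $\R\backslash\Sigma$, we may normalize $\psi_\pm$ to be a nontrivial solution that depends analytically on $\zeta$ and lies in $H^1$ near $\pm\infty$.
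 The zeros of $\psi_\pm(\,\cdot\,,x)$ are then simple and coincide with the poles of $M_\pm(\,\cdot\,,x)$.
 We write $\sigma_\pm(x)$ for the set of these poles in $\R\backslash\Sigma$.

 \begin{lemma}\label{lemM}
  There are finite non-negative measures $\nu_{\pm,x}$, supported in a bounded interval that only depends on a bound for the energy, such that
  \begin{align}\label{eqnMrep}
   M_\pm(\zeta,x)=\zeta-\kappa-u(x)+\int_\R\frac{d\nu_{\pm,x}(s)}{s-\zeta}.
  \end{align}
  Weak convergence in $\D$ implies weak convergence of the measures $m_x$ for every $x$, and of the measures $\nu_{\pm,x}$ if the limit satisfies $\mu(\{x\})=0$.
 \end{lemma}

 \begin{proof}
  For $|\zeta|>2\|K\|$, both $L^{-1}$ and $1/g$ are uniformly bounded.
  By Lemma~\ref{lemLoc}, the function $n=\psi_+^\qd/\psi_+$ is thus analytic in $z$ on the corresponding disc around zero and bounded there, uniformly in $x$.
  Its expansion $n=-\frac12+n_1z+n_2z^2+\cdots$ may be inserted into the Riccati equation
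  \begin{align*}
   n'=\frac14-z(u+\kappa)-z^2\mu-2zu'n-n^2.
  \end{align*}
  This first gives $(n_1-u-\kappa)'=n_1-u-\kappa$.
  As $n_1$ is bounded, we arrive at
  \begin{align}\label{eqnn12}
   n_1=u+\kappa, \qquad n_2=\bigl(n_2+(u+\kappa)^2\bigr)'+\mu+(u+\kappa)^2.
  \end{align}
  Hence $M_+=-2\zeta n$ has the form~\eqref{eqnMrep} with $2\nu_{+,x}(\R)=n_2(x)$.
  The other sign is treated in the same way.

  Along a weakly convergent sequence, the solutions $\psi_\pm/\psi_\pm(x)$ for fixed non-real $\zeta$ are bounded in $H^1$ on the respective half-lines.
  According to Lemma~\ref{lemLoc}, they converge to the corresponding solutions for the limit.
  So $M_\pm(\zeta,x)$ converges if $\mu(\{x\})=0$, and $G(\zeta,x)$ converges for all $x$ by the first formula in~\eqref{eqnGM}.
  Since the supports stay bounded, the measures converge weakly.
 \end{proof}

 For the state of rest $(0,dx)$ one has $M_\pm=1/G=\sqrt R$, and both measures in~\eqref{eqnMrep} are equal to the measure $\nu_0$ on $\Sigma$ given by
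 \begin{align}
  d\nu_0(s)=\frac1\pi\sqrt{|R(s)|}\,ds.
 \end{align}
 From now on, values of analytic functions on $\Sigma$ are non-tangential limits from the upper half-plane $\C_+$.
 The solitary waves can be recognized as follows.

 \begin{proposition}\label{propRefl}
  Let $c\in\R\backslash\Sigma$.
  Suppose that for every $x\in\R$, the measure $m_x$ is supported on $\Sigma\cup\{c\}$ and $\I G(s,x)>0$ for almost all $s\in\Sigma$.
  Then $(u,\mu)$ is either the state of rest or a translate of $(Q_c,\mu_c)$, and $m_x(\{c\})=u(x)/\sqrt{R(c)}$.
 \end{proposition}

 \begin{proof}
  The function $G(\,\cdot\,,x)$ is negative to the left of $\Sigma\cup\{c\}$, positive to the right of it and strictly decreasing between $c$ and $c_*$.
  Hence there is a point $d(x)$ in the closure of this gap such that, within the gap, $G$ is positive to the left and negative to the right of $d(x)$.
  The bounded harmonic function $\arg G$ is now known almost everywhere on $\R$.
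  Together with $G\sim1/\zeta$ at infinity, this forces
  \begin{align}\label{eqnGrefl}
   G(\zeta,x)=\frac{\zeta-d(x)}{(\zeta-c)\sqrt{R(\zeta)}}.
  \end{align}
  A comparison with~\eqref{eqnGM} and~\eqref{eqnMrep} at infinity gives $d=c-u$, and thereby the mass at $c$.
  Note that $d$ is bounded away from zero.

  If $\psi_\pm$ are normalized to have Wronskian one, then $g'^2-1=4g\psi_+'\psi_-'$ and $g''=2(k^2-q)g+2\psi_+'\psi_-'$.
  Thus $2gg''-g'^2+1=4(k^2-q)g^2$ holds in $H^{-1}_{\mathrm{loc}}(\R)$, which by~\eqref{eqnGrefl} becomes the polynomial identity
  \begin{align}\label{eqnPoly}
   2\zeta(\zeta-d)\,d\,u''-\zeta^2u'^2+R(\zeta)(\zeta-c)^2=\bigl(\zeta^2-2\zeta(u+\kappa)-\dip\bigr)(\zeta-d)^2.
  \end{align}
  Its constant and quadratic coefficients yield
  \begin{align*}
   \dip=\frac{c^2}{d^2}, \qquad 2d\,u''=u'^2+2d\,u-u^2-4\kappa u+1-\frac{c^2}{d^2}.
  \end{align*}
  Consequently, $u$ is real analytic, and setting $\zeta=d(x)$ in~\eqref{eqnPoly} shows that $u'^2=W_c(u)$.
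  If $u$ vanishes identically, then $\dip=dx$.
  Otherwise, differentiation gives $2u''=W_c'(u)$, and at a maximum of $|u|$ we have $R(d)=0$, that is, $u=c-c_*$.
  So $u$ is a translate of $Q_c$ and $\dip$ is the same translate of $\rho_c^2dx$.
 \end{proof}

\section{Trace formulas}\label{secTF}

 Both of our trace formulas rest on one contour integral.
 By an outer function we mean a function that belongs to the Smirnov class together with its reciprocal; see \cite{du70}.
 Nonzero Herglotz--Nevanlinna functions are outer in $\C_+$.

 \begin{lemma}\label{lemCont}
  Let $F$ be a real meromorphic function outside of $\Sigma$ that is analytic and positive at infinity.
  Suppose that $F$ is outer in $\C_+$ and that its argument is bounded there outside of every neighborhood of zero.
  If $A$ is the coefficient of $1/\zeta$ in the expansion of $\sqrt R\log F$ at infinity, then
  \begin{align}\label{eqnCont}
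   4A+4\int_\Sigma\log|F|\,d\nu_0+\sum_{F(c)=0}E(c)=\sum_{F(c)=\infty}E(c).
  \end{align}
  The sums run over $\R\backslash\Sigma$ with multiplicities and may both be infinite.
 \end{lemma}

 \begin{proof}
  For large $r$, symmetry and Cauchy's theorem give
  \begin{align*}
   -\pi A=\lim_{\eps\downarrow0}\int_{-r}^r\bigl(\im\sqrt R\,\log|F|+\re\sqrt R\,\arg F\bigr)(s+\I\eps)\,ds.
  \end{align*}
  Since $F$ is outer, $\log|F(\,\cdot+\I\eps)|$ converges in $L^1(-r,r)$ and the first term contributes $\pi\int\log|F|\,d\nu_0$.
  The second term is uniformly bounded, because near zero one has $\re\sqrt R=\OO(\eps)$ and $\arg F=\OO(1/\eps)$.
  It tends to zero almost everywhere on $\Sigma$.
  For $\pm(s-c_\pm)>0$, the limit of $\pm\frac1\pi\arg F$ is the number of zeros minus the number of poles beyond $s$.
  It remains to recall~\eqref{eqnEc}.
 \end{proof}

 Given a finite measure $\nu=r\,\nu_0+\nu^\perp$ with $\nu^\perp$ singular to $\nu_0$, we introduce the relative entropy
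 \begin{align}\label{eqnS}
  S(\nu)=\int_\Sigma\Bigl(\log\frac1r+r-1\Bigr)d\nu_0+\nu^\perp(\R)=\int_\Sigma\log\frac1r\,d\nu_0+\nu(\R)-\nu_0(\R).
 \end{align}
 The first integrand is non-negative, and $S$ is weakly lower semicontinuous on measures supported in a fixed compact interval \cite[Section~5]{kisi03}.
 For $\nu=\nu_{\pm,x}$, the density is $r=\im M_\pm/\sqrt{|R|}$.

 \begin{proposition}\label{propHalf}
  With $I_+(x)=[x,\infty)$ and $I_-(x)=(-\infty,x)$, we have
  \begin{align}\label{eqnHalf}
   \En(I_\pm(x))=u(x)^2+2S(\nu_{\pm,x})+\sum_{c\in\sigma_\pm(x)}E(c), \quad x\in\R.
  \end{align}
 \end{proposition}

 \begin{proof}
  The two cases being symmetric, we consider the plus sign and call the right-hand side $\cS(x)\in[0,\infty]$.
  For $x<y$, let $\tau=\int_x^y\rho$ and
  \begin{align*}
   F(\zeta)=\E^{k\tau}\,\frac{\psi_+(\zeta,y)}{\psi_+(\zeta,x)}.
  \end{align*}
  If $\chi$ is the solution with $\chi(x)=0$ and $\chi^\qd(x)=1$, then constancy of its Wronskian with $\psi_+$ implies
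  \begin{align}\label{eqnFfac}
   \frac1F=\frac{\E^{-k\tau}\chi(y)}{2\zeta}\biggl(M_+(\zeta,y)+2\zeta\frac{\chi^\qd(y)}{\chi(y)}\biggr).
  \end{align}
  By~\eqref{eqnLag}, the bracket is a Herglotz--Nevanlinna function and $\chi(y)$ has only real zeros.

  We claim that $\chi(y)$, as a function of $z$, is of Cartwright class with exponential type $\tau$; compare \cite[Section~2]{ec17}.
  In fact, the vector $Y$ with the components $f$ and $(f^\qd-f/2)/z$ satisfies
  \begin{align*}
   Y'=\begin{pmatrix}\frac12&0\\-u-u'-\kappa&-\frac12\end{pmatrix}Y+z\begin{pmatrix}0&1\\-1&0\end{pmatrix}\begin{pmatrix}\mu&u'\\u'&1\end{pmatrix}Y.
  \end{align*}
  The last matrix is non-negative, its absolutely continuous part has determinant $\rho^2$ and its singular part has rank one.
  Conjugating with the unimodular fundamental matrix for $z=0$ and changing the independent variable, we obtain a canonical system whose Hamiltonian $H$ satisfies $\int\sqrt{\det H}=\tau$.
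  By the Krein--de Branges formula \cite{re18}, the nonzero real combinations of the entries in a column of its transfer matrix are of Cartwright class and have type $\int\sqrt{\det H}$.
  The function $z\chi(y)$ is such a combination.

  It follows that $\E^{-\I z\tau}\chi(y)$ is outer for $\im z<0$.
  Since $k-\I z$ is bounded there, we see from~\eqref{eqnFfac} that $F$ meets the requirements of Lemma~\ref{lemCont}.
  In the notation of the proof of Lemma~\ref{lemM}, we have $\log F=k\tau+\int_x^y(n+zu')$.
  Using~\eqref{eqnn12} along with
  \begin{align*}
   k\sqrt R=\frac{R}{2\zeta}, \qquad \sqrt R=\zeta-\kappa-\frac{1+\kappa^2}{2\zeta}+\OO(\zeta^{-2}),
  \end{align*}
  one computes
  \begin{align*}
   4A & =-2\tau+(1+\kappa^2)(y-x)+\int_x^y\bigl(n_2-2\kappa(u+\kappa+u')\bigr) \\
      & =\En([x,y))+(n_2+u^2)\big|_x^y.
  \end{align*}
  Moreover, constancy of the Wronskian of $\psi_+$ and $\bar\psi_+$ for real $\zeta$ shows that $|F|^2=\im M_+(\,\cdot\,,x)/\im M_+(\,\cdot\,,y)$ almost everywhere on $\Sigma$, in the sense that the two imaginary parts differ by this factor.
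  Because $n_2(x)=2\nu_{+,x}(\R)$, equation~\eqref{eqnCont} turns into
  \begin{align}\label{eqnStep}
   \cS(x)=\En([x,y))+\cS(y).
  \end{align}

  Letting $y\to\infty$, we get $\cS(x)\geq\En([x,\infty))$.
  In view of~\eqref{eqnStep}, it is enough to prove the converse inequality when $\mu(\{x\})=0$.
  For $j\in\N$, keep $u$ and $\dip$ on $(-\infty,j]$, continue $\dip$ by the Lebesgue measure, and continue $u$ linearly on $[j,j+1]$ and by zero afterwards.
  The resulting pairs converge weakly to $(u,\mu)$ and satisfy $\cS_j(j+1)=0$.
  Thus~\eqref{eqnStep} yields $\cS_j(x)=\En_j([x,\infty))\to\En([x,\infty))$.
  The measures $\nu_{+,x}$ converge weakly by Lemma~\ref{lemM}, so that every point of $\sigma_+(x)$ is a limit of poles for the truncated pairs.
  Lower semicontinuity of $S$ now gives $\cS(x)\leq\liminf\cS_j(x)$.
 \end{proof}

 In particular, the functions $\log\im M_\pm(\,\cdot\,,x)$ are locally integrable in the interior of $\Sigma$.
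 The {\em transmission probability} is defined almost everywhere on $\Sigma$ by
 \begin{align}\label{eqnT}
  T=|G|^2\im M_+\im M_-=\frac{4\im M_+\im M_-}{|M_++M_-|^2}\in(0,1].
 \end{align}
 It does not depend on $x$ since $|\psi_\pm|^2\im M_\pm$ and $G/(\psi_+\psi_-)$ do not.
 For compactly supported perturbations of the state of rest, it is the squared modulus of the usual transmission coefficient.

 \begin{corollary}\label{corFull}
  The total energy is given by
  \begin{align}\label{eqnFull}
   \En(\R)=\sum_{c\in\sigma}E(c)+2\int_\Sigma\log\frac1T\,d\nu_0.
  \end{align}
 \end{corollary}

 \begin{proof}
  The zeros of a nontrivial solution $f$ form a null set, as $f^\qd$ vanishes almost everywhere on it.
  We may thus choose $x$ with $w_c(x)>0$ for all $c\in\sigma$.
  Then $\sigma_+(x)$ and $\sigma_-(x)$ are disjoint, because a common point would give an eigenfunction that vanishes at $x$.
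  Their union is the set of zeros of $F=\sqrt R\,G(\,\cdot\,,x)$, whose set of poles is $\sigma$.
  From~\eqref{eqnGM} and~\eqref{eqnMrep}, the coefficient in Lemma~\ref{lemCont} for this function is found to be
  \begin{align*}
   2A=u(x)^2+\nu_{+,x}(\R)+\nu_{-,x}(\R)-2\nu_0(\R).
  \end{align*}
  The claim follows by adding the two formulas in~\eqref{eqnHalf} and inserting~\eqref{eqnCont}.
 \end{proof}

 \begin{remark}
  We claim little originality for this section.
  For $\kappa=0$, the absolutely continuous spectrum was determined in \cite{eckoku22}, and trace formulas of Killip--Simon type for generalized indefinite strings, with applications to~\eqref{eqnISP}, are due to Eckhardt and Kostenko \cite{ecko24}.
  Proofs have been given because we need the identities in exactly this form and for all $\kappa$.
 \end{remark}

\section{The conservative flow}\label{secFlow}

 For the rest of the article, $(u,\mu)$ is a global conservative solution.
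 The quantities introduced so far then depend on $t$ as well.
 Our first task is to justify the second half of the Lax pair at this level of regularity; for an approach in Lagrangian coordinates see \cite{ecgr17}.

 \begin{proposition}\label{propLax}
  There are functions $\phi(\zeta,x,t)$ and $\vartheta(\zeta,x,t)$, jointly continuous, analytic in $\zeta\in\C\backslash\{0\}$ and real for real $\zeta$, that solve~\eqref{eqnISP} for every $t\geq0$ and
  \begin{align}\label{eqnLaxt}
   f_t=-(\zeta+u)f_x+\frac12u_xf
  \end{align}
  in the sense of distributions.
  Their Wronskian is equal to $z$ at all times, and at $(x,t)=(0,0)$ they satisfy $\phi=1$, $\vartheta^\qd=z$ and $\phi^\qd=\vartheta=0$.
 \end{proposition}

 \begin{proof}
  The matrix function
  \begin{align*}
   \bV=\begin{pmatrix}0&-\zeta\\ -\frac\zeta4+\frac{u+\kappa}2+z(P-u^2-2\kappa u)&0\end{pmatrix}
  \end{align*}
  is continuous, bounded and uniformly H\"older continuous in $x$ with exponent $1/2$.
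  With the help of $P-P_{xx}=u^2+2\kappa u+\frac12\mu$, one verifies that
  \begin{align}\label{eqnZC}
   \bU_t-(\bV-u\bU)_x+[\bU,\bV]=\begin{pmatrix}z\,\partial_xr_1&0\\-zr_1-z^2r_2&-z\,\partial_xr_1\end{pmatrix}=0,
  \end{align}
  where $r_1$ and $r_2$ are the differences of the two sides of the equations in~\eqref{eqnWeak}.

  A superscript $\eps$ will indicate convolution in $x$ with a standard mollifier supported in $[-\eps,\eps]$.
  All bounds below are locally uniform in $\zeta\neq0$.
  Setting $\bA^\eps=(\bV-u\bU)^\eps$, we infer from~\eqref{eqnZC} that
  \begin{align*}
   \bZ_\eps:=\bU^\eps_t-\bA^\eps_x+[\bU^\eps,\bA^\eps]=[\bU^\eps,\bV^\eps]-[\bU,\bV]^\eps-[\bU^\eps,(u\bU)^\eps-u\bU^\eps].
  \end{align*}
  Let $a=1+(|u_x|)^\eps$ and $b=\int_{x-\eps}^{x+\eps}|u_x|$.
  The first two terms on the right-hand side add up to $\OO(\sqrt\eps(a+\mu^\eps))$.
  The last one is $\OO(ab(a+\mu^\eps))$, since $\mu$ only appears in the lower left entry and a commutator contains no product of two such entries.
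  As $a\leq1+Cb/\eps$, the Cauchy--Schwarz inequality leads to
  \begin{align}\label{eqnZeps}
   |\bZ_\eps|\leq C\eta_\eps(t)(a+\mu^\eps), \qquad \eta_\eps(t)=\sqrt\eps+\sup_{x\in\R}\int_{x-\eps}^{x+\eps}u_x(y,t)^2dy.
  \end{align}
  The functions $\eta_\eps$ are uniformly bounded and tend to zero pointwise.

  The integrals of $a+\mu^\eps$ over unit intervals are uniformly bounded.
  So we can pick $x_\eps\in[0,1]$ such that $\int_0^\infty\E^{-t}(a+\mu^\eps)(x_\eps,t)dt\leq C$.
  Starting from the identity matrix at $(x_\eps,0)$, define $\Phi_\eps$ by first solving $\Phi_t=\bA^\eps\Phi$ along the line $x=x_\eps$ and then $\Phi_x=\bU^\eps\Phi$ for each $t$.
  These matrices are unimodular and locally bounded, uniformly in $\eps$.
  The difference $\Psi=\partial_t\Phi_\eps-\bA^\eps\Phi_\eps$ vanishes at $x_\eps$ and solves $\Psi_x=\bU^\eps\Psi+\bZ_\eps\Phi_\eps$, whence it is locally $\OO(\eta_\eps(t))$ by~\eqref{eqnZeps}.
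  Each entry $f$ in the first row of $\Phi_\eps$ therefore satisfies
  \begin{align*}
   f_t=-z(uu_x)^\eps f-(\zeta+u^\eps)(f_x-zu_x^\eps f)+\OO(\eta_\eps(t)).
  \end{align*}
  Both $f_x$ and $f_t$ are bounded in $L^2_{\mathrm{loc}}(\R)$, locally uniformly in time.
  Hence these entries are equicontinuous and converge, locally uniformly in $(\zeta,x,t)$, along a sequence $\eps\to0$.
  The two limits satisfy~\eqref{eqnLaxt}.
  By Jensen's inequality, the pairs $(u^\eps,\mu^\eps)$ lie in $\D$ and have bounded energy.
  Lemma~\ref{lemLoc} thus shows that the limits solve~\eqref{eqnISP} and have Wronskian one for every $t$.
  Suitable linear combinations of them have the required initial values.
 \end{proof}

 Let us mark quantities at $(x,t)=(0,0)$ with a superscript $0$ and normalize
 \begin{align}\label{eqnpsi}
  \psi_\pm(\zeta,x,t)=\phi(\zeta,x,t)\mp M_\pm^0(\zeta)\vartheta(\zeta,x,t).
 \end{align}

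 \begin{corollary}\label{corIso}
  For non-real $\zeta$, the solutions~\eqref{eqnpsi} lie in $H^1$ near $\pm\infty$ at all times.
  One has $G=G^0\psi_+\psi_-$ and, almost everywhere on $\Sigma$,
  \begin{align}\label{eqnImM}
   |\psi_\pm(s,x,t)|^2\im M_\pm(s,x,t)=\im M_\pm^0(s).
  \end{align}
  The set $\sigma$, the function $T$ and the total energy are independent of time.
 \end{corollary}

 \begin{proof}
  If $f$ is a linear combination of $\phi$ and $\vartheta$, then~\eqref{eqnLaxt} and Lemma~\ref{lemLoc} give $\|f_t\|_{L^2(J)}\leq C\|f\|_{L^2(J)}$, with the same constant for all unit intervals $J$.
  The norms $\|f\|_{L^2(J)}$ thus change at most by a factor $\E^{\pm Ct}$, so that square integrability near either endpoint does not depend on time.
  This proves the assertions about $\psi_\pm$ and $\sigma$.
  The two identities hold because Wronskians are constant in $x$ and $t$.
  The rest follows from~\eqref{eqnT} and~\eqref{eqnFull}.
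 \end{proof}

 As a substitute for Jost asymptotics, we will compare $\psi_\pm$ with exponentials, uniformly in space and time.
 We write $A\lesssim B$ if for every bounded subset of $\C_+$ there are constants $C$ and $N$, independent of $x$ and $t$, such that $A\leq C(\im\zeta)^{-N}B$ on this set.

 \begin{lemma}\label{lemPhase}
  We have
  \begin{align}\label{eqnPh1}
   \Bigl|\log\bigl|\psi_\pm\E^{\pm k(x-\zeta t)}\bigr|\Bigr|\lesssim\sqrt{1+|x|+t}.
  \end{align}
  Furthermore, there are real numbers $\alpha(x,t)$ and $\beta(x,t)$ of size $\OO(\sqrt{1+|x|+t})$ such that
  \begin{align}\label{eqnPh2}
   \Bigl|\log\bigl|\psi_\pm\E^{\pm\theta/2}\bigr|\Bigr|\lesssim1, \qquad \theta=2k(x-\zeta t)+\frac{\alpha z+\beta z^2}{k}.
  \end{align}
 \end{lemma}

 \begin{proof}
  The quantities $|z|$, $|k|$, $|g|^{\pm1}$, $\|q\|_{H^{-1}}$ and $\|L^{-1}\|$ are all $\lesssim1$.
  So is $1/\re k$: For real $\xi$, the polynomial $\zeta^2(k^2+\xi^2)$ has two real zeros and leading coefficient at least $1/4$, and the choice $\xi=\im k$ gives $8|\zeta|^2|k|\re k\geq(\im\zeta)^2$.

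  We first work at a fixed time.
  With $\gamma_y=\E^{-k|\cdot-y|}/(2k)$, the resolvent identity reads
  \begin{align*}
   g(\zeta,y)=\frac1{2k}+q(\gamma_y^2)+(q\gamma_y)(L^{-1}q\gamma_y).
  \end{align*}
  Writing $q=q_0+q_1'$ with $q_0$, $q_1\in L^2(\R)$, we see that $p(y)=\|q\gamma_y\|_{H^{-1}}$ satisfies
  \begin{align*}
   p(y)^2\lesssim\int_\R\bigl(|q_0(s)|^2+|q_1(s)|^2\bigr)\E^{-2\re k|s-y|}ds.
  \end{align*}
  Thus $p$ vanishes at infinity and its norms in $L^2(\R)$ and $L^\infty(\R)$ are $\lesssim1$.
  The identity $1/g-2k=-2k(2kg-1)+(2kg-1)^2/g$ now yields
  \begin{align}\label{eqnginv}
   \Bigl|\frac1g-2k\Bigr|\lesssim p(y), \qquad \Bigl|\frac1g-2k+q\bigl(\E^{-2k|\cdot-y|}\bigr)\Bigr|\lesssim p(y)^2.
  \end{align}
  The function $\E^{-2k|\cdot|}-\E^{-|\cdot|}/(2k)$ has mean zero, so it has a primitive whose norm in $H^1(\R)$ is $\lesssim1$.
  Integrating the second estimate in~\eqref{eqnginv}, we obtain
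  \begin{align}\label{eqnInt}
   \biggl|\int_a^b\Bigl(\frac1g-2k\Bigr)dy+\frac{q(\chi_{a,b})}{k}\biggr|\lesssim1, \qquad \chi_{a,b}=\frac12\int_a^b\E^{-|\cdot-y|}dy,
  \end{align}
  uniformly in $a$ and $b$.
  Here, $q(\chi_{a,b})$ is a combination of $z$ and $z^2$ with real coefficients that do not depend on $\zeta$.

  Next, define the continuous function $\Xi$ of $(x,t)$ by $\psi_-/\psi_+=\E^{2k(x-\zeta t)+\Xi}$ and $\Xi(0,0)=0$.
  Then
  \begin{align}\label{eqnpsisq}
   \psi_\pm^2\E^{\pm2k(x-\zeta t)}=\frac{G}{G^0}\E^{\mp\Xi},
  \end{align}
  while~\eqref{eqnGM} and~\eqref{eqnLaxt} show that $\Xi$ has the continuous partial derivatives
  \begin{align*}
   \Xi_x=\frac1g-2k, \qquad \Xi_t=-\zeta\Bigl(\frac1g-2k\Bigr)-\frac ug.
  \end{align*}
  At each time, their norms in $L^2(\R)$ are $\lesssim1$.
  For any $y$, we may write
  \begin{align}\label{eqnPath}
   \Xi(x,t)=\int_0^y\Xi_x(r,0)dr+\int_0^t\Xi_t(y,r)dr-\int_x^y\Xi_x(r,t)dr.
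  \end{align}
  Averaging over $y\in[x,x+t]$ and applying the Cauchy--Schwarz inequality gives $|\Xi|\lesssim\sqrt{|x|+t}$, which proves~\eqref{eqnPh1}.

  On the other hand, the middle term in~\eqref{eqnPath} tends to zero as $y\to\infty$ by~\eqref{eqnginv} and dominated convergence.
  For fixed $(x,t)$, the estimate~\eqref{eqnInt} hence provides real numbers $\alpha_y$ and $\beta_y$, independent of $\zeta$, with
  \begin{align*}
   \limsup_{y\to\infty}\Bigl|\Xi(x,t)-\frac{\alpha_yz+\beta_yz^2}{k}\Bigr|\lesssim1.
  \end{align*}
  At $\zeta=\I$, the numbers $z$ and $z^2$ are linearly independent over $\R$.
  Therefore, $(\alpha_y,\beta_y)$ has an accumulation point $(\alpha,\beta)$ of the claimed size, and~\eqref{eqnPh2} follows from~\eqref{eqnpsisq}.
 \end{proof}

 The first of these estimates already determines where the eigenfunctions are.

 \begin{lemma}\label{lemEV}
  For each $c\in\sigma$, the following hold with constants that may depend on $c$.
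  \begin{enumerate}
   \item One has $\log w_c(x,t)\leq-2k(c)|x-ct|+C\sqrt{1+|x|+t}$.
   \item If $x_c(t)$ is the smallest point at which $w_c(\,\cdot\,,t)$ is maximal, then $w_c(x_c(t),t)$ is bounded away from zero and $x_c(t)=ct+\OO(\sqrt t)$ as $t\to\infty$.
   \item If $v\in\R$ and $\pm(c-v)>0$, then the distance from $c$ to $\sigma_\pm(vt,t)$ tends to zero as $t\to\infty$.
  \end{enumerate}
 \end{lemma}

 \begin{proof}
  After a spatial translation, we may assume that $w_c(0,0)>0$; this only replaces $vt$ in~(iii) by $vt+\OO(1)$.
  Then $G^0$ has a pole at $c$, so that $M_\pm^0$ are analytic near $c$ with $M_+^0(c)=-M_-^0(c)$.
  The functions $\psi_\pm$ are thus analytic on a fixed disc around $c$ and
  \begin{align}\label{eqnpsic}
   \psi_+(c,x,t)^2=\psi_-(c,x,t)^2=\frac{w_c(x,t)}{w_c(0,0)}.
  \end{align}
  By symmetry, \eqref{eqnPh1} holds in the lower half of this disc too.
  Lemma~\ref{lemA1} applied to $\psi_\pm\E^{\pm k(x-\zeta t)}$ proves~(i).

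  A real eigenfunction $f$ satisfies $\int f'^2+k^2f^2dx=q(f^2)\leq C\|f\|_\infty\|f\|_{H^1}$.
  Hence $\|f\|_{H^1}\leq C\|f\|_\infty$ uniformly in time, and~(ii) follows from~\eqref{eqnwc} and~(i).

  Suppose that~(iii) fails.
  Then $\psi_\pm(\,\cdot\,,x,t)$ has no zeros on some fixed disc around $c$ for a sequence of points with $t\to\infty$ and $x=vt+\OO(1)$.
  Lemma~\ref{lemA1} now applies to the reciprocal of $\psi_\pm\E^{\pm k(x-\zeta t)}$ and gives
  \begin{align*}
   \log|\psi_\pm(c,x,t)|\geq k(c)|c-v|t-C\sqrt t.
  \end{align*}
  This contradicts~\eqref{eqnpsic} since $w_c\leq1$.
 \end{proof}

\section{Long-time asymptotics}\label{secLT}

 Consider a sequence of points $(x_n,t_n)$ with $t_n\to\infty$ and $x_n/t_n\to v\in\R$.
 By Lemma~\ref{lemComp}, the translates $(u,\mu)(x_n+\cdot\,,t_n)$ converge weakly along a subsequence.
 In the next two statements, we assume that they converge to $(u_*,\mu_*)$ and mark all quantities of the limit with an asterisk.

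 \begin{proposition}\label{propLim}
  We have $\I G_*(s,0)>0$ for almost all $s\in\Sigma$.
  Moreover,
  \begin{align}\label{eqnlogconv}
   \log\im M_\pm(s,x_n,t_n)\,ds\to\log\frac{T(s)}{|G_*(s,0)|}\,ds
  \end{align}
  vaguely on the open set $\Sigma_\pm(v)$ of all nonzero $s\in(c_-,c_+)$ with $\pm(\vg(s)-v)>0$.
 \end{proposition}

 \begin{proof}
  The sets $\Sigma_\pm(v)$ cover $\Sigma$ up to finitely many points.
  It is thus enough to work on a small compact interval $I$ around a point of $\Sigma_-(v)$; for $\Sigma_+(v)$, one exchanges the indices $\pm$ and reverses the sign of $\theta$.
  We may also pass to subsequences freely.
  Let $D_+$ be the open upper half-disc with diameter $I$, let $\theta_n$ be the function in~\eqref{eqnPh2} at $(x_n,t_n)$ and set
  \begin{align*}
   h_{n,\pm}(\zeta)=\psi_\pm(\zeta,x_n,t_n)\E^{\pm\theta_n(\zeta)/2}.
  \end{align*}
  By~\eqref{eqnPh2} and Montel's theorem, we can assume that these functions converge in $\C_+$ to some $h_\pm$.
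  Corollary~\ref{corIso} and Lemma~\ref{lemM} give
  \begin{align}\label{eqnhh}
   G^0h_{n,+}h_{n,-}=G(\,\cdot\,,x_n,t_n), \qquad G^0h_+h_-=G_*(\,\cdot\,,0).
  \end{align}

  The functions $\theta_n$ continue analytically across $I$ and are purely imaginary on $I$.
  Near $I$, the quotients $\theta_n/t_n$ converge uniformly to $2k(v-\zeta)$, whose derivative satisfies
  \begin{align*}
   \I\frac{d}{d\zeta}\bigl(2k(v-\zeta)\bigr)\Big|_{\zeta=s}=\frac{(1+\kappa s)(v-\vg(s))}{s^2\sqrt{|R(s)|}}>0, \quad s\in I.
  \end{align*}
  If $I$ is small enough, integration along vertical segments yields a $\delta>0$ such that
  \begin{align}\label{eqnRetheta}
   \re\theta_n(\zeta)\geq\delta\,t_n\im\zeta, \quad \zeta\in D_+,
  \end{align}
  for all large $n$.

  In order to control the boundary values, we combine~\eqref{eqnGM} with Corollary~\ref{corIso} to get
  \begin{align}\label{eqnImG}
   |G^0|^2\bigl(|\psi_+|^2\im M_-^0+|\psi_-|^2\im M_+^0\bigr)=-2\im G
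  \end{align}
  almost everywhere on $\Sigma$.
  The integral of the right-hand side is at most $2\pi$.
  By Proposition~\ref{propHalf}, there is an outer function in $\C_+$ whose modulus on $I$ is the minimum of one and the two functions $|G^0|(\im M_\pm^0)^{1/2}$, and which is unimodular on the rest of $\R$.
  Let $B$ be its quotient by $(M_+^0+\I)(M_-^0+\I)$, which is outer and bounded by one.
  Each function $Bh_{n,\pm}$ is bounded on $D_+$ in view of~\eqref{eqnpsi}.
  By~\eqref{eqnPh2} and~\eqref{eqnImG}, both sequences $Bh_{n,\pm}$ satisfy the hypotheses of Lemma~\ref{lemA2}.
  By~\eqref{eqnRetheta}, so does $\E^{-\theta_n}Bh_{n,+}$, and its limit in $D_+$ is zero.
  We conclude that
  \begin{align}\label{eqnweakh}
   h_{n,\pm}\rightharpoonup h_\pm, \qquad \E^{-\theta_n}h_{n,+}\rightharpoonup0
  \end{align}
  weakly in $L^2$ on every subset of $I$ where $|B|$ is bounded away from zero.

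  Since $\phi$ and $\vartheta$ are real on $I$, it follows from~\eqref{eqnpsi} that $\bar\psi_+=(1-b)\psi_++b\psi_-$ there, with the bounded function $b=\I G^0\im M_+^0$.
  In other words,
  \begin{align*}
   \bar h_{n,+}=(1-b)\E^{-\theta_n}h_{n,+}+bh_{n,-}.
  \end{align*}
  The coefficient $b$ does not depend on $n$, so that~\eqref{eqnweakh} implies $\bar h_+=bh_-$.
  Together with~\eqref{eqnhh} and~\eqref{eqnT}, this shows that
  \begin{align}\label{eqnmodh}
   |h_+|^2=\I G_*(\,\cdot\,,0)\im M_+^0, \qquad |h_-|^2=\frac{|G_*(\,\cdot\,,0)|\im M_-^0}{T}
  \end{align}
  almost everywhere on $I$.
  As the boundary values of $G_*$ are nonzero almost everywhere, the first claim follows.
  By~\eqref{eqnhh}, the products $B^2h_{n,+}h_{n,-}$ and $B^2h_+h_-$ are outer.
  The second part of Lemma~\ref{lemA2} thus shows that $\log|h_{n,-}|$ converges vaguely to $\log|h_-|$ inside $I$.
  Because of~\eqref{eqnImM} and~\eqref{eqnmodh}, this is~\eqref{eqnlogconv}.
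 \end{proof}

 \begin{corollary}\label{corLim}
  If $v\notin\sigma$, then $(u_*,\mu_*)$ is the state of rest.
  If $x_n=x_c(t_n)$ for some $c\in\sigma$, then $(u_*,\mu_*)=(Q_c,\mu_c)$.
 \end{corollary}

 \begin{proof}
  Fix $x\in\R$.
  Proposition~\ref{propLim} for the points $(x_n+x,t_n)$ gives $\I G_*(\,\cdot\,,x)>0$ almost everywhere on $\Sigma$.
  By Lemma~\ref{lemM}, the measure $m_{*,x}$ is supported on $\Sigma\cup\sigma$ and its mass at $c\in\sigma$ is the limit of $w_c(x_n+x,t_n)$.
  This limit vanishes for $c\neq v$ by Lemma~\ref{lemEV}~(i).
  If $v\notin\sigma$, then Proposition~\ref{propRefl} applies with any $c\in\R\backslash\Sigma$, and the absence of a point mass forces $u_*=0$.
  In the second case, Lemma~\ref{lemEV}~(ii) shows that $m_{*,x}(\{c\})=u_*(x)/\sqrt{R(c)}$ has a positive maximum at $x=0$.
  Among the possibilities in Proposition~\ref{propRefl}, this leaves only $(Q_c,\mu_c)$.
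 \end{proof}

 This corollary does not yet say anything about the density $\rho$ or about convergence in the energy norm.
 Both will be supplied by the trace formulas.
 For a finite set $F\subseteq\sigma$, we introduce the remainders
 \begin{align}
 \begin{split}
  u_F(x,t) & =u(x,t)-\sum_{c\in F}Q_c(x-x_c(t)), \\
  \eta_F(x,t) & =\rho(x,t)-1-\sum_{c\in F}\bigl(\rho_c(x-x_c(t))-1\bigr),
 \end{split}
 \end{align}
 as well as their energy measure
 \begin{align}
  \En_F(\,\cdot\,,t)=\bigl(u_F^2+(\partial_xu_F)^2+\eta_F^2\bigr)dx+\dips(\,\cdot\,,t).
 \end{align}

 \begin{theorem}\label{thmMain}
  Let $(u,\mu)$ be a global conservative solution, and let $\sigma$ and $T$ be the eigenvalues and the transmission probability of its initial data.
  Then there are positions $x_c(t)=ct+\OO(\sqrt t)$, $c\in\sigma$, such that
  \begin{align}\label{eqnMain}
  \begin{split}
   \lim_{t\to\infty}\int_\R\varphi\Bigl(\frac xt\Bigr)d\En_F(x,t) & =\sum_{c\in\sigma\backslash F}E(c)\varphi(c) \\
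   & \qquad+\frac2\pi\int_\Sigma\varphi(\vg(s))\log\frac1{T(s)}\sqrt{|R(s)|}\,ds
  \end{split}
  \end{align}
  for every finite set $F\subseteq\sigma$ and every bounded continuous function $\varphi$ on $\R$.
 \end{theorem}

 \begin{proof}
  {\em Distribution of the energy.}
  We begin with $F=\emptyset$, where the right-hand side of~\eqref{eqnMain} defines a measure $\Lambda$.
  Since $\vg$ is a non-constant rational function, the part of $\Lambda$ that comes from the integral is absolutely continuous.
  Corollaries~\ref{corFull} and~\ref{corIso} show that $\Lambda(\R)=\En(\R,t)$ for all $t$.

  Let $v\in\R\backslash\sigma$.
  By Corollary~\ref{corLim}, the translates of the solution by $vt$ converge weakly to the state of rest.
  The measures $\nu_\pm(t)$ in~\eqref{eqnMrep} at the point $(vt,t)$ thus converge weakly to $\nu_0$ by Lemma~\ref{lemM}.
  Take a continuous function $0\leq\chi\leq1$ with compact support in $\Sigma_\pm(v)$.
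  Because the first integrand in~\eqref{eqnS} is non-negative, we have
  \begin{align*}
   S(\nu_\pm(t))\geq\int\chi\log\frac{\sqrt{|R|}}{\im M_\pm(\,\cdot\,,vt,t)}\,d\nu_0+\int\chi\,d\nu_\pm(t)-\int\chi\,d\nu_0.
  \end{align*}
  According to~\eqref{eqnlogconv} with $G_*=1/\sqrt R$, the right-hand side tends to $\int\chi\log(1/T)d\nu_0$.
  We insert this into~\eqref{eqnHalf}, estimate the sum there by means of Lemma~\ref{lemEV}~(iii) and let $\chi$ increase to one on $\Sigma_\pm(v)$.
  The result is
  \begin{align*}
   \liminf_{t\to\infty}\En(I_\pm(vt),t)\geq\sum_{c\in\sigma\cap I_\pm(v)}E(c)+2\int_{\Sigma_\pm(v)}\log\frac1T\,d\nu_0=\Lambda(I_\pm(v)).
  \end{align*}
  The two energies on the left add up to $\Lambda(\R)$, and so do the two lower bounds.
  Hence $\En(I_\pm(vt),t)\to\Lambda(I_\pm(v))$ for all $v\notin\sigma$, which proves~\eqref{eqnMain} for $F=\emptyset$.

  {\em Convergence of the density.}
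  Let $c\in\sigma$.
  The translates of the solution by $x_c(t)$ converge weakly to $(Q_c,\mu_c)$ by Corollary~\ref{corLim}.
  Suppose that $\bar\rho-1$ is a weak limit of the corresponding translates of $\rho-1$ along a sequence of times.
  By Lemma~\ref{lemComp}, we have $\bar\rho\leq\rho_c$, and the translated energy measures converge vaguely to a measure with total mass
  \begin{align*}
   E(c)+2\int_\R(\rho_c-\bar\rho)dx.
  \end{align*}
  Since $x_c(t)/t\to c$, the first part of the proof bounds this mass by $\Lambda(\{c\})=E(c)$.
  Thus $\bar\rho=\rho_c$.

  {\em Removal of the solitary waves.}
  Regard $X(t)=(u,u_x,\rho-1)$ as an element of $L^2(\R;\R^3)$ and let $X_c(t)$ be the translate of $(Q_c,Q_c',\rho_c-1)$ that is centered at $x_c(t)$.
  We have just seen that $\langle X,X_c\rangle\to E(c)$.
  In addition, $\langle X_c,X_{c'}\rangle\to0$ for $c\neq c'$, and $(\varphi(\,\cdot/t)-\varphi(c))X_c\to0$ in norm.
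  Expanding the square in $\En_F=|X-\sum_{c\in F}X_c|^2dx+\dips$, we find that the limit in~\eqref{eqnMain} exists and equals $\int\varphi\,d\Lambda-\sum_{c\in F}E(c)\varphi(c)$.
 \end{proof}

 When $\sigma$ is finite, the choice $F=\sigma$ gives~\eqref{eqnIntro}.
 In general, the solitary waves have to be removed gradually.

 \begin{corollary}\label{corRad}
  There are finite sets $F(t)$ increasing to $\sigma$ such that~\eqref{eqnIntro} holds for $\En_{\mathrm{rad}}(\,\cdot\,,t)=\En_{F(t)}(\,\cdot\,,t)$.
  As $t\to\infty$, one then has the following.
  \begin{enumerate}
   \item $\En_{\mathrm{rad}}(J_t,t)\to0$ for all intervals $J_t$ of length $o(t)$. In particular,
   \begin{align*}
    \sup_{x\in\R}\,\Bigl|u(x,t)-\sum_{c\in F(t)}Q_c(x-x_c(t))\Bigr|\to0.
   \end{align*}
   \item The energy of the remainder in the region $x/t\notin\vg(\Sigma)$ tends to zero. For $\kappa=0$, this is the region $|x|>t$.
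   \item $\En_{\mathrm{rad}}(\R,t)\to0$ if and only if $T=1$ almost everywhere.
  \end{enumerate}
 \end{corollary}

 \begin{proof}
  The sum of all $E(c)$ is finite and weak convergence of finite measures is metrizable, so the sets $F(t)$ are obtained from Theorem~\ref{thmMain} by a diagonal argument.
  As the limit measure in~\eqref{eqnIntro} has no point masses, the distribution functions converge uniformly.
  This implies all three claims, the supremum being controlled by the $H^1$ norms on unit intervals.
 \end{proof}

 Another consequence is the asymptotic stability of all solitary waves under perturbations in the energy space.

 \begin{corollary}
  For every $c\in\R\backslash\Sigma$ and $\eps>0$ there is a $\delta>0$ with the following property.
  If the initial data of a global conservative solution satisfy $\dips=0$ and $\|u-Q_c\|_{H^1}+\|\rho-\rho_c\|_{L^2}<\delta$, then there is a $c'\in\sigma$ with $|c'-c|<\eps$ such that
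  \begin{align*}
   \lim_{t\to\infty}\En_{\{c'\}}(\R,t)<\eps, \qquad \lim_{t\to\infty}\En_{\{c'\}}\bigl([c't-\ell(t),c't+\ell(t)],t\bigr)=0
  \end{align*}
  whenever $\ell(t)=o(t)$.
 \end{corollary}

 \begin{proof}
  Theorem~\ref{thmMain} for the solitary wave itself shows that $c$ is an eigenvalue for $(Q_c,\mu_c)$.
  By Lemma~\ref{lemM}, the perturbed data have an eigenvalue $c'$ that tends to $c$ as $\delta\to0$.
  The first limit equals $\En(\R,0)-E(c')$, which tends to zero as well.
  The second one vanishes because the measure in~\eqref{eqnMain} for $F=\{c'\}$ has no mass at $c'$.
 \end{proof}

 \begin{remark}
  Theorem~\ref{thmMain} describes the intensity of the radiation but not its phase, and it locates the solitary waves only up to $\OO(\sqrt t)$.
  No rate of convergence is asserted.
 \end{remark}

\appendix

\section{Analytic functions near the real axis}\label{App}

 Let $I=[a,b]$ be a compact interval, $D$ the open disc with diameter $I$, $D_+$ its upper half and $N\in\N$.
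 Denote with $\Delta\subset D_+$ the open isosceles triangle with base $I$ and base angles $\pi/(6N)$.
 The function
 \begin{align*}
  w(\zeta)=(\zeta-a)^{-N}(b-\zeta)^{-N}
 \end{align*}
 satisfies $|\arg w|\leq\pi/6$ in $\Delta$, and there is a constant $C_0$ such that
 \begin{align}\label{eqnw}
  (\im\zeta)^{-N}\leq C_0\re w(\zeta)
 \end{align}
 on the two slanted sides.
 Our first lemma is an elementary case of the theorems of Levinson and Domar \cite{do57}.

 \begin{lemma}\label{lemA1}
  If $h$ is analytic near the closure of $D$ and $\log|h|\leq A|\im\zeta|^{-N}$ in $D$ for some $A>0$, then $\log|h|\leq CA$ at the center of $D$, where $C$ only depends on $I$ and $N$.
 \end{lemma}

 \begin{proof}
  By~\eqref{eqnw}, the function $h\E^{-C_0Aw}$ is bounded by one on the boundary of the rhombus formed by $\Delta$ and its mirror image.
  The claim follows from the maximum principle.
 \end{proof}

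 \begin{lemma}\label{lemA2}
  Let $h_n$ be bounded analytic functions on $D_+$ that converge pointwise to $h$, and suppose that for some constant $A>0$
  \begin{align*}
   \log|h_n(\zeta)|\leq A(\im\zeta)^{-N}, \qquad \int_I|h_n(s)|^2ds\leq A.
  \end{align*}
  Then $h$ has non-tangential limits almost everywhere on $I$, and $h_n\to h$ weakly in $L^2(I)$.
  If $\tilde h_n\to\tilde h$ is a second such sequence and all products $h_n\tilde h_n$ as well as $h\tilde h$ are restrictions of outer functions in $\C_+$, then $\log|h_n|ds\to\log|h|ds$ vaguely on $(a,b)$.
 \end{lemma}

 \begin{proof}
  We identify $\Delta$ with the unit disc by a conformal map.
  Since all angles are less than $\pi$, harmonic measure has a bounded density with respect to arc length, which is continuous and positive on $(a,b)$.
  By~\eqref{eqnw}, the bounded functions $f_n=h_n\E^{-C_0Aw}$ have modulus at most one on the slanted sides, so they form a bounded sequence in the Hardy space $H^2$.
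  Hence they converge weakly in $H^2$ to $f=h\E^{-C_0Aw}$.
  This gives weak convergence of $h_n$ on compact subintervals of $(a,b)$, and thus on $I$.

  Define $\tilde f_n$ and $\tilde f$ in the same way.
  Restrictions of outer functions to $\Delta$ are outer, and so is $\E^{-w}$ because $w$ takes values in a sector and therefore belongs to the Hardy space of exponent one.
  The products $f_n\tilde f_n$ and $f\tilde f$ are consequently outer.
  As all factors belong to $H^2$, the functions $f_n$ and $f$ are outer themselves.
  Thus $\log|f_n|$ and $\log|f|$ are the Poisson integrals of their boundary values.
  These boundary values are bounded in $L^1$, since their positive parts are and their means converge.
  Pointwise convergence of the Poisson integrals now implies that they converge weakly as measures, which proves the second claim.
 \end{proof}

\begin{thebibliography}{99}

\bibitem{bokoshte09}
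A.\ Boutet de Monvel, A.\ Kostenko, D.\ Shepelsky and G.\ Teschl, {\em Long-time asymptotics for the Camassa--Holm equation}, SIAM J.\ Math.\ Anal.\ {\bf 41} (2009), 1559--1588.

\bibitem{brpe00}
S.\ V.\ Breimesser and D.\ B.\ Pearson, {\em Asymptotic value distribution for solutions of the Schr\"odinger equation}, Math.\ Phys.\ Anal.\ Geom.\ {\bf 3} (2000), 385--403.

\bibitem{brco07}
A.\ Bressan and A.\ Constantin, {\em Global conservative solutions of the Camassa--Holm equation}, Arch.\ Ration.\ Mech.\ Anal.\ {\bf 183} (2007), 215--239.

\bibitem{chlizh06}
M.\ Chen, S.-Q.\ Liu and Y.\ Zhang, {\em A two-component generalization of the Camassa--Holm equation and its solutions}, Lett.\ Math.\ Phys.\ {\bf 75} (2006), 1--15.

\bibitem{chlaliwa26}
R.\ M.\ Chen, Y.\ Lan, Y.\ Liu and Z.\ Wang, {\em Asymptotic stability of smooth solitons and multi-solitons for the Camassa--Holm equation}, arXiv:2601.17793.

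\bibitem{chliqi11}
R.\ M.\ Chen, Y.\ Liu and Z.\ Qiao, {\em Stability of solitary waves of a generalized two-component Camassa--Holm system}, arXiv:1009.2449.

\bibitem{coiv08}
A.\ Constantin and R.\ I.\ Ivanov, {\em On an integrable two-component Camassa--Holm shallow water system}, Phys.\ Lett.\ A {\bf 372} (2008), 7129--7132.

\bibitem{do57}
Y.\ Domar, {\em On the existence of a largest subharmonic minorant of a given function}, Ark.\ Mat.\ {\bf 3} (1957), 429--440.

\bibitem{du70}
P.\ L.\ Duren, {\em Theory of $H^p$ Spaces}, Academic Press, New York, 1970.

\bibitem{ec17}
J.\ Eckhardt, {\em The inverse spectral transform for the conservative Camassa--Holm flow with decaying initial data}, Arch.\ Ration.\ Mech.\ Anal.\ {\bf 224} (2017), 21--52.

\bibitem{ecgr17}
J.\ Eckhardt and K.\ Grunert, {\em A Lagrangian view on complete integrability of the two-component Camassa--Holm system}, J.\ Integrable Syst.\ {\bf 2} (2017).

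\bibitem{ecko14}
J.\ Eckhardt and A.\ Kostenko, {\em An isospectral problem for global conservative multi-peakon solutions of the Camassa--Holm equation}, Comm.\ Math.\ Phys.\ {\bf 329} (2014), 893--918.

\bibitem{ecko24}
J.\ Eckhardt and A.\ Kostenko, {\em Trace formulas and inverse spectral theory for generalized indefinite strings}, Invent.\ Math.\ {\bf 238} (2024); arXiv:2311.01189.

\bibitem{eckoku22}
J.\ Eckhardt, A.\ Kostenko and T.\ Kukuljan, {\em On the absolutely continuous spectrum of generalized indefinite strings II}, Israel J.\ Math.\ {\bf 250} (2022); arXiv:1906.05106.

\bibitem{ecte13}
J.\ Eckhardt and G.\ Teschl, {\em On the isospectral problem of the dispersionless Camassa--Holm equation}, Adv.\ Math.\ {\bf 235} (2013), 469--495.

\bibitem{grhora12}
K.\ Grunert, H.\ Holden and X.\ Raynaud, {\em Global solutions for the two-component Camassa--Holm system}, Comm.\ Partial Differential Equations {\bf 37} (2012), 2245--2271.

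\bibitem{guyi10}
C.\ Guan and Z.\ Yin, {\em Global existence and blow-up phenomena for an integrable two-component Camassa--Holm shallow water system}, J.\ Differential Equations {\bf 248} (2010), 2003--2014.

\bibitem{hoiv11}
D.\ D.\ Holm and R.\ I.\ Ivanov, {\em Two-component CH system: inverse scattering, peakons and geometry}, Inverse Problems {\bf 27} (2011), 045013.

\bibitem{kisi03}
R.\ Killip and B.\ Simon, {\em Sum rules for Jacobi matrices and their applications to spectral theory}, Ann.\ of Math.\ (2) {\bf 158} (2003), 253--321.

\bibitem{kivi19}
R.\ Killip and M.\ Vi\c{s}an, {\em KdV is well-posed in $H^{-1}$}, Ann.\ of Math.\ (2) {\bf 190} (2019), 249--305.

\bibitem{li15}
X.\ Liu, {\em Stability of the train of $N$ solitary waves for the two-component Camassa--Holm shallow water system}, arXiv:1509.08044.

\bibitem{mo18}
L.\ Molinet, {\em A Liouville property with application to asymptotic stability for the Camassa--Holm equation}, Arch.\ Ration.\ Mech.\ Anal.\ {\bf 230} (2018), 185--230.

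\bibitem{olro96}
P.\ J.\ Olver and P.\ Rosenau, {\em Tri-Hamiltonian duality between solitons and solitary-wave solutions having compact support}, Phys.\ Rev.\ E {\bf 53} (1996), 1900--1906.

\bibitem{re11}
C.\ Remling, {\em The absolutely continuous spectrum of Jacobi matrices}, Ann.\ of Math.\ (2) {\bf 174} (2011), 125--171.

\bibitem{re18}
C.\ Remling, {\em Spectral Theory of Canonical Systems}, De Gruyter, Berlin, 2018.

\bibitem{voyu02}
A.\ Volberg and P.\ Yuditskii, {\em On the inverse scattering problem for Jacobi matrices with the spectrum on an interval, a finite system of intervals or a Cantor set of positive length}, Comm.\ Math.\ Phys.\ {\bf 226} (2002), 567--605.

\bibitem{zama76}
V.\ E.\ Zakharov and S.\ V.\ Manakov, {\em Asymptotic behavior of non-linear wave systems integrated by the inverse scattering method}, Soviet Phys.\ JETP {\bf 44} (1976), 106--112.

\end{thebibliography}

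\end{document}
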